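\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\rd}{\,{\rm d}}
\newcommand{\ee}{{\rm e}}
\newcommand{\one}{{\bf 1}}
\newcommand{\id}{{\rm id}}
\newcommand{\HS}{{\rm HS}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\Ent}{{\rm Ent}}
\newcommand{\cK}{\mathcal{K}}

\title{Learning a convex body from random points suffers from the curse of dimensionality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many uniform random points are needed to recover an unknown convex body in $\R^d$ up to a relative error $\varepsilon$ in volume. For small fixed $\varepsilon$, Goyal and Rademacher showed in 2009 that $\exp(c\sqrt d)$ points are necessary, whereas the convex hull of the sample needs $d^{(1/2+o(1))d}$ points.

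We prove that exponentially many points are necessary for every $\varepsilon<1$. Moreover, for $2^{-d}\le\varepsilon\le1/2$ the minimal number of points lies between $(c/\varepsilon)^{(d+1)/2}$ and $(C\varepsilon^{-1}\log(d/\varepsilon))^{d/2}$, with absolute constants $c,C$. Thus neither of the two earlier bounds has the right order.

One step of the lower bound parallels a method of Novak and Pillichshammer for positive quadrature formulas. The upper bound uses a diffusion that comes from optimal transport. A second application of the lower bound concerns monotone sets.
\end{abstract}

\centerline{\begin{minipage}{130mm}
{\em Keywords:} Convex bodies, set estimation, curse of dimensionality, information complexity, optimal transport\\
{\em MSC 2020:} 52A23, 62G05, 65Y20, 68Q32
\end{minipage}}

\section{Introduction and main results}\label{sec:intro}

For a Borel set $K\subseteq\R^d$ with volume $0<|K|<\infty$ let $f_K:=\one_K/|K|$ be the uniform density on $K$. Probability densities are compared in the total variation distance $\dist(f,g):=1-\int\min(f,g)$. For two sets,
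$$\dist(f_K,f_L)=1-\frac{|K\cap L|}{\max(|K|,|L|)}.$$
If this number equals $\varepsilon<1$, then the relative symmetric difference $|K\triangle L|/|K|$ lies between $\varepsilon$ and $2\varepsilon/(1-\varepsilon)$.

Let $K$ be an unknown convex body, i.e., a compact convex set with non-empty interior. An algorithm $A_N$, which may be randomized, receives independent uniform points $X_1,\ldots,X_N$ from $K$ and returns a probability density. The $N$-th minimal error and the information complexity are
$$e(N,d):=\inf_{A_N}\sup_K\E\,\dist\big(f_K,A_N(X_1,\ldots,X_N)\big)$$
and
$$N(\varepsilon,d):=\min\{N\in\N\ :\ e(N,d)\le\varepsilon\}.$$
One speaks of the curse of dimensionality if $N(\varepsilon,d)$ is at least exponential in $d$ for some fixed $\varepsilon>0$.

For fixed $d$ the order of $e(N,d)$ is $N^{-2/(d+1)}$, see \cite{MT} and the survey \cite{Br}. The constants in this statement depend on $d$, so it does not decide whether the curse is present. For small fixed $\varepsilon$ and large $d$, the best bounds that we are aware of are the following.
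\begin{itemize}
\item Goyal and Rademacher \cite{GR} proved that $N(\varepsilon,d)\ge\exp(c\sqrt{d/\varepsilon})$. Eldan \cite{El} showed that even estimating $|K|$ takes $\exp(d^{\kappa})$ points for some $\kappa>0$.
\item The convex hull of the sample gives $N(\varepsilon,d)\le d^{(1/2+o(1))d}$. Its worst case is the ball \cite{Gro}, where it really needs this many points \cite{BCGTT}.
\end{itemize}
For the related problem of learning a convex set from labeled Gaussian points, Klivans, O'Donnell and Servedio \cite{KOS} showed that the logarithm of the complexity is of order $\sqrt d$, up to a factor $\log d$. So the question is whether $\log N(\varepsilon,d)$ behaves like $\sqrt d$, like $d\log d$, or like something in between. Our two main results answer it.

\begin{thm}\label{thm1}
For all $d\ge2$ and $N\in\N$ we have
$$e(N,d)\ge\frac1{174}\,N^{-2/(d+1)}.$$
Furthermore, if $m\in\N$, $d\ge2m$ and $N\le2^{d/(2m)}$, then $e(N,d)\ge1-\ee^{-m/348}$.
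\end{thm}

\begin{thm}\label{thm2}
There is an absolute constant $C$ such that for all $d\ge2$ and $\varepsilon\in[2^{-d},1/2]$ we have
$$N(\varepsilon,d)\le\left(\frac{C\log(d/\varepsilon)}{\varepsilon}\right)^{d/2}.$$
The algorithm behind this bound returns the uniform density of a convex body.
\end{thm}

Both theorems are proved in Section~\ref{sec:proofs}. They have the following immediate consequences.

\begin{cor}\label{cor1}
For the recovery of convex bodies from uniform points we have:
\begin{itemize}
\item The curse of dimensionality holds for every $\varepsilon\in(0,1)$. More precisely, there are $c_\varepsilon,C_\varepsilon>0$ such that, for all large $d$,
$$c_\varepsilon\,d\le\log N(\varepsilon,d)\le\tfrac12\,d\log\log d+C_\varepsilon\,d.$$
\item If $d\to\infty$, $\varepsilon\ge2^{-d}$ and $\log(1/\varepsilon)/\log\log d\to\infty$, then
$$\log N(\varepsilon,d)=\left(\tfrac12+o(1)\right)d\log(1/\varepsilon).$$
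\end{itemize}
\end{cor}

We do not know whether the logarithm in Theorem~\ref{thm2} can be removed. Hence, for fixed $\varepsilon$, the order of $\log N(\varepsilon,d)$ is determined only up to a factor $\log\log d$. No claim about running time is made.

The formulation of one step in the proof of Theorem~\ref{thm1} follows Novak and Pillichshammer \cite[Section~3]{NP}. To fool a positive quadrature formula, they attach to each node $y$ a non-negative function $s_y$ that agrees at $y$ with a worst-case function $h$ and has an exponentially smaller integral. By positivity it then suffices to compare $h$ with the sum $f^*$ of these functions. In our setting the nodes are the sample points, $h$ describes the initial uncertainty about $K$, and $f^*$ bounds the part of it that the sample removes. The hard instances are balls with randomly deleted caps. Such bodies appear in \cite{Naz,KOS} and, with a Poisson process of caps, in \cite{El}. For recent results on polytopes close to a high-dimensional ball see \cite{GHK}.

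\begin{rem}
The proof of Theorem~\ref{thm1} also gives the lower bound $\frac1{87}N^{-2/(d+1)}$ for the squared Hellinger loss $\int(\sqrt f-\sqrt g)^2$. In particular, this bound holds for the estimation of log-concave densities. There the same rate was obtained by Kim and Samworth \cite{KS} with a constant that is exponentially small in $d$.
\end{rem}

Throughout, $B$ is the Euclidean unit ball, $|x|$ is the Euclidean norm of a vector, and $C$ is an absolute constant that may change from line to line.

\section{Relation to the average case setting}\label{sec:avg}

Let $K$ be a random set with distribution $\pi$, and let $e_N(\pi)$ be the infimum over all $A_N$ of the expected error. Write $\E_N$ for the conditional expectation given $X_1,\ldots,X_N$, and let $K'$ be a copy of $K$ that is conditionally independent given these points. The central quantity is
$$a_N(\pi):=\E\,\frac{|K\cap K'|}{\sqrt{|K|\,|K'|}}=\E\,\big\|\E_N\sqrt{f_K}\big\|_{L_2}^2.$$
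Put $\bar f_N:=\E_Nf_K$ and $\Ent(f):=-\int f\log f$. All random sets below lie in a fixed bounded set and have volume bounded away from zero.

\begin{lem}\label{le:avg}
We have
$$1-\sqrt{a_N(\pi)}\le e_N(\pi)\le2(1-a_N(\pi))\le2\,\E\big[\Ent(\bar f_N)-\log|K|\big].$$
If $K=K_1\times\cdots\times K_m$ with independent factors $K_l\sim\pi_l$, then $a_N(\pi)=\prod_{l=1}^m a_N(\pi_l)$.
\end{lem}

\begin{proof}
For the output $g$ of any algorithm, the Cauchy--Schwarz inequality gives
$$\E\int\min(g,f_K)\le\E\int\sqrt{gf_K}=\E\int\sqrt g\;\E_N\sqrt{f_K}\le\sqrt{a_N(\pi)}.$$
For the second inequality let the algorithm return $f_{K'}$. With $\alpha=|K\cap K'|/\sqrt{|K||K'|}$ we have $\dist(f_K,f_{K'})\le1-\alpha^2\le2(1-\alpha)$. Next, the squared Hellinger distance is at most the relative entropy, so
$$1-a_N(\pi)=\E\big\|\sqrt{f_K}-\E_N\sqrt{f_K}\big\|_{L_2}^2\le\E\big\|\sqrt{f_K}-\bar f_N^{1/2}\big\|_{L_2}^2\le\E\int f_K\log\frac{f_K}{\bar f_N}.$$
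The last term equals $\E[\Ent(\bar f_N)-\log|K|]$. For a product, the pairs formed by $K_l$ and the $l$-th blocks of the sample points are independent for $l=1,\ldots,m$. Hence $\E_N\sqrt{f_K}$ is a tensor product of independent factors.
\end{proof}

\section{A general lower bound}\label{sec:gen}

Let $D_0\subseteq D\subseteq\R^d$ be bounded Borel sets of positive volume. Let $(H_u)_{u\in U}$ be a jointly measurable family of subsets of $D\setminus D_0$, which we call holes, and let $\Lambda$ be a finite measure on $U$. For a Poisson process $\Pi$ on $U$ with intensity $\Lambda$ put
$$K=K_\Pi:=D\setminus\bigcup_{u\in\Pi}H_u,$$
and denote the distribution of $K$ by $\pi$. For $x,y\in D$ define
$$h(x):=\Lambda(\{u:x\in H_u\})\quad\mbox{and}\quad s_y(x):=\Lambda(\{u:x\in H_u,\ y\in H_u\}).$$
Then $s_y\ge0$ and $s_y(y)=h(y)$, which are the two properties required in \cite{NP}. Write $I(f):=\int_Df(x)\rd x$.

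\begin{thm}\label{thm:gen}
Assume that $h\le1/4$ on $D$ and that $|H_u|\le\beta|D_0|$ for all $u\in U$. Then
$$a_N(\pi)\le1-\frac{I(h)}{2\ee\,|D|}\quad\mbox{whenever }N\beta\le\frac12.$$
\end{thm}

\begin{proof}
Given the sample, the distribution of $\Pi$ has a density proportional to
$$w(\Pi):=|K_\Pi|^{-N}\,\one(X_1,\ldots,X_N\in K_\Pi)$$
with respect to the Poisson distribution. Adding one hole divides the volume by a factor in $[1,1+\beta]$. Hence $w(\Pi+\delta_u)\le(1+\beta)^Nw(\Pi)\le2w(\Pi)$ for all $u$, and $w(\Pi+\delta_u)\ge w(\Pi)$ if $H_u$ contains no sample point.

Fix $x\in D$. Let $Z$ be the number of $u\in\Pi$ with $x\in H_u$, and let $p_k$ be the conditional probability of $Z=k$ given the sample. The Mecke equation \cite[Theorem~4.1]{LP} states that
$$\E\sum_{u\in\Pi}F(u,\Pi)=\int\E F(u,\Pi+\delta_u)\rd\Lambda(u)\quad\mbox{for measurable }F\ge0.$$
With the sample kept fixed, it yields for $k\ge1$
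$$k\,\E\big[w(\Pi)\one(Z=k)\big]=\int_{\{u:\,x\in H_u\}}\E\big[w(\Pi+\delta_u)\one(Z=k-1)\big]\rd\Lambda(u).$$
The upper bound on $w$ gives $kp_k\le2h(x)p_{k-1}$, and therefore $p_0\ge\ee^{-2h(x)}\ge\ee^{-1/2}$.

Now let $f^*:=\sum_{i=1}^Ns_{X_i}$. Since $\Lambda$ is a positive measure, the holes that contain $x$ but no sample point have measure at least $h(x)-f^*(x)$. The lower bound on $w$ thus gives $p_1\ge(h(x)-f^*(x))_+\,p_0$. The conditional probability of $x\in K\setminus K'$ is $p_0(1-p_0)\ge p_0p_1$, and so
$$\E_N|K\setminus K'|\ge\ee^{-1}\big(I(h)-I(f^*)\big).$$
A sample point falls into a given hole with probability at most $\beta$. Hence
$$\E\,I(s_{X_i})=\int|H_u|\,\mathbb P(X_i\in H_u)\rd\Lambda(u)\le\beta I(h),$$
and $\E|K\setminus K'|\ge\ee^{-1}(1-N\beta)I(h)$. Finally, the inequality of arithmetic and geometric means and the symmetry between $K$ and $K'$ show that
$$a_N(\pi)\le\E\,\frac{|K\cap K'|}{|K|}\le1-\frac{\E|K\setminus K'|}{|D|}.$$
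This proves the claim.
\end{proof}

\section{The proofs of Theorems~\ref{thm1} and \ref{thm2}}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Let $t\in(0,1/4]$, $D=B$, $D_0=(1-t)B$ and
$$H_u=\{x\in B:\langle u,x\rangle>1-t\}\quad\mbox{for }u\in S^{d-1}.$$
Then $K_\Pi$ is a convex body. Let $\theta$ be the normalized surface measure of $H_u\cap S^{d-1}$, and let $\Lambda$ be the uniform measure on $S^{d-1}$ of total mass $1/(4\theta)$. The function $h$ increases with $|x|$ and equals $1/4$ on $S^{d-1}$.

Let $b$ be the area of the flat base of $H_u$. The sector spanned by $0$ and $H_u$ has volume $\theta|B|=|H_u|+(1-t)b/d$, and $H_u$ contains a cone of volume $tb/d$. Hence $|H_u|\ge t\theta|B|$ and
$$I(h)=\frac{|H_u|}{4\theta}\ge\frac t4\,|D|.$$
If $\omega$ is the volume of the unit ball of $\R^{d-1}$, then $|B|\ge2\omega/d$ and
$$|H_u|\le\omega\int_0^t(2s)^{(d-1)/2}\rd s=\frac{\omega\,(2t)^{(d+1)/2}}{d+1}\le\frac{(2t)^{(d+1)/2}}{2}\,|B|.$$
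Since $(1-t)^2\ge1/2$, we may take $\beta=\frac12(4t)^{(d+1)/2}$. Theorem~\ref{thm:gen} gives
\begin{equation}\label{eq:ball}
a_N(\pi)\le1-\frac t{8\ee}\quad\mbox{for }N\le(4t)^{-(d+1)/2}.
\end{equation}

Choose $t=\frac14N^{-2/(d+1)}$. The first assertion follows from Lemma~\ref{le:avg}, because $e(N,d)\ge e_N(\pi)$, $1-\sqrt a\ge(1-a)/2$ and $64\ee<174$.

For the second assertion write $d=d_1+\cdots+d_m$ with $d_l\ge\lfloor d/m\rfloor$. Take the product of $m$ independent bodies of the above kind in these dimensions, with $t=1/8$. Since $N\le2^{(d_l+1)/2}$, inequality \eqref{eq:ball} applies to each factor. By Lemma~\ref{le:avg} we get $e(N,d)\ge1-(1-\frac1{174})^{m/2}\ge1-\ee^{-m/348}$.
\end{proof}

The plan for the upper bound is as follows. By Lemma~\ref{le:avg} we have to show that the level sets $S$ of $\bar f_N$ are not much larger than $K$. We represent most points of a set about as large as $S$, up to a small shift, as local averages over $S$. The averaging operator has few large singular values, so the sample determines its action on $f_K$. The same points are then close to averages over $K\cap S$, and these belong to $K$ by convexity.

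Call a probability measure on $\R^d$ \emph{regular} if it has a density $\ee^{-W}$, where $W$ is $C^\infty$ and the eigenvalues of $\nabla^2W$ lie between two positive constants. We use the following known results.
\begin{itemize}
\item[(F1)] If $Q$ is a convex body with centroid $0$ and polar body $Q^\circ$, then there is an invertible linear map $J$ such that $JQ$ and $J^{-\top}Q^\circ$ can each be covered by $C^d$ translates of $B$. This is Milman's $M$-position, see \cite{MP}.
\item[(F2)] If $\mu$ and $\nu$ are regular, then there is a $C^\infty$ convex function $\Phi$ such that $\nabla\Phi$ maps $\mu$ to $\nu$ and the eigenvalues of $\nabla^2\Phi$ lie between two positive constants. This is Brenier's map. See \cite{CF} for the smoothness and \cite{Ca,CP} for the bounds.
\item[(F3)] In this situation let $\nu$ have the density $\ee^{-V}$. The complete weighted Riemannian manifold $(\R^d,\nabla^2\Phi,\mu)$ has non-negative Bakry--\'Emery curvature, and its weighted Laplacian is
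$$Lf={\rm tr}\big((\nabla^2\Phi)^{-1}\nabla^2f\big)-\langle\nabla V\circ\nabla\Phi,\nabla f\rangle.$$
This is due to Kolesnikov \cite{Ko}. See Klartag \cite{Kl} for the use of such metrics in convex geometry.
\item[(F4)] On such a manifold, with distance $\varrho$, the operator $L$ is essentially self-adjoint on $C_c^\infty\subset L_2(\mu)$, and the $P_t=\ee^{tL}$ are Markov kernels \cite{BGL}. Wang's Harnack inequality \cite{Wa} states that
$$(P_sf(x))^2\le P_s(f^2)(x')\,\exp\big(\varrho(x,x')^2/(2s)\big).$$
\item[(F5)] If $Y$ is a bounded random vector with a density, then $\E\psi(Y)-\int\ee^\psi$ has a finite maximum over all upper semicontinuous concave $\psi$. For the maximizer, $\ee^\psi$ is a probability density, and $\int\phi\,\ee^\psi\le\E\phi(Y)$ for all convex $\phi$ \cite[Section~2]{DSS}. By Strassen's theorem \cite{St} there is then a coupling with $Z\sim\ee^\psi$ and $\E[Y\mid Z]=Z$.
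\end{itemize}
Below, $\|\cdot\|_\HS$ is the Hilbert--Schmidt norm, $\id(x)=x$, and operators act on vector-valued functions componentwise.

\begin{lem}\label{le:diff}
Let $Q$ be a convex body with centroid $0$, let $\mu$ be regular, and let $\eta>0$. There are a self-adjoint Markov semigroup $P_t=\ee^{tL}$ on $L_2(\mu)$ and a Borel set $G$ such that
\begin{itemize}
\item[(a)] $\mu(G)\ge\mu(4Q-2Q)-1000^{-d}$;
\item[(b)] $\|\one_GP_s\|_\HS^2\le(C/s)^{d/2}$ for $s\in(0,1]$;
\item[(c)] for $t>0$ we have $\id=P_t\id+tq_t+r_t$, where $q_t$ takes values in $Q$ and $\|r_t\|_{L_2(\mu)}\le t\eta$.
\end{itemize}
\end{lem}

\begin{proof}
Let $V_0(y):=\max_{x\in Q}\langle x,y\rangle$. For a standard Gaussian vector $\xi$ and $\sigma>0$ put
$$V(y):=\E V_0(y+\sigma\xi)+\sigma|y|^2/2.$$
The probability measure $\nu$ proportional to $\ee^{-V}$ is regular, and $\nabla V(y)=q(y)+\sigma y$ with $q(y)\in Q$. Under the density proportional to $\ee^{-V_0}$, the function $V_0$ has the Gamma distribution with shape $d$. So it exceeds $20d$ with probability at most $2^d\ee^{-10d}<1000^{-d}$. We have $V\ge V_0$, and $V\to V_0$ as $\sigma\to0$. By dominated convergence we can fix $\sigma$ such that
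$$\nu(20d\,Q^\circ)\ge1-1000^{-d}\quad\mbox{and}\quad\sigma\|\id\|_{L_2(\nu)}\le\eta.$$
Take $\Phi$, $L$ and $P_t$ from (F2)--(F4). Then (a) holds for
$$G:=\{x\in4Q-2Q\ :\ \nabla\Phi(x)\in20d\,Q^\circ\}.$$

By (F3), $L\,\id=-q\circ\nabla\Phi-\sigma\nabla\Phi$. Both $\id$ and $L\,\id$ are square integrable, so $\id$ lies in the domain of $L$. Now (c) follows from $\id-P_t\id=-\int_0^tP_sL\,\id\rd s$ and the convexity of $Q$.

For (b) we use Minty's parametrization of the graph of a monotone map. With $J$ from (F1) put $z(x):=d^{1/2}Jx+d^{-1/2}J^{-\top}\nabla\Phi(x)$. Measuring the length of a straight segment, we find
\begin{align*}
\varrho(x,x')^2&\le\int_0^1\big\langle\nabla^2\Phi(x'+\tau(x-x'))(x-x'),x-x'\big\rangle\rd\tau\\
&=\langle x-x',\nabla\Phi(x)-\nabla\Phi(x')\rangle\le\tfrac14|z(x)-z(x')|^2.
\end{align*}
By (F1), $z(G)$ is covered by $C^d$ balls of radius $26\sqrt d$, and hence by $(C/s)^{d/2}$ balls of radius $\sqrt{sd}$. So $G$ splits into at most $(C/s)^{d/2}$ cells $G_i$ on which $\varrho^2\le sd$. Integrating the Harnack inequality over $x'\in G_i$ gives
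$$\mu(G_i)\,(P_sf(x))^2\le\ee^{d/2}\|f\|_{L_2(\mu)}^2\quad\mbox{for }x\in G_i.$$
Thus the kernel of $P_s$ satisfies $\|p_s(x,\cdot)\|^2_{L_2(\mu)}\le\ee^{d/2}/\mu(G_i)$ on $G_i$. Each cell contributes at most $\ee^{d/2}$ to $\|\one_GP_s\|_\HS^2$, which proves (b).
\end{proof}

\begin{lem}\label{le:key}
Let $Q$ be a convex body with centroid $0$ and $B\subseteq Q\subseteq dB$. Let $S\subseteq3Q-2Q$ be a Borel set of positive volume, equipped with its uniform probability measure. Let $\delta\in[100^{-d},1/100]$, $t\in(0,1]$ and $\lambda\ge d$. Then there is a linear operator $T$ from $L_2(S)$ to a Hilbert space with
$$\|T\|\le2\quad\mbox{and}\quad\|T\|_\HS^2\le(C\lambda/d)^{d/2}$$
that has the following property. Let $K\supseteq Q$ be a convex body, let $A\ge1$, and let $\rho:S\to[0,A]$ be a Borel function that vanishes outside $K$. Put $w(x):=(\rho(x)-1)\,(5d,x)\in\R^{d+1}$. If
\begin{equation}\label{eq:cond}
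\|Tw\|+12\,dA\,\ee^{-t\lambda}\le t\delta,
\end{equation}
then $|S|\le\ee^{7\delta+2td}\,|K|$.
\end{lem}

\begin{proof}
Let $Y$ be uniform on $S$ and take $\psi$ and $Z$ from (F5). Note that $Z\in3Q-2Q$. The function $c\mapsto c\,\E\psi(Y)-\int\ee^{c\psi}$ is maximal at $c=1$, so $\E\psi(Y)=\E\psi(Z)$. Hence Jensen's inequality $\E[\psi(Y)\mid Z]\le\psi(Z)$ is an equality almost surely. Another application of Jensen's inequality gives
\begin{equation}\label{eq:L2}
\int\ee^{2\psi}=\E\,\ee^{\psi(Z)}\le\E\,\ee^{\psi(Y)}\le\frac1{|S|}.
\end{equation}

Let $\mu_\sigma$ be the distribution of $X=Z+\sigma\xi$, where $\xi$ is an independent standard Gaussian vector. Define a Markov kernel from $\R^d$ to $S$ by $Mf(x):=\E[f(Y)\mid X=x]$. It is a contraction from $L_2(S)$ to $L_2(\mu_\sigma)$. Since $M\id(X)=\E[Z\mid X]$, we have $\|M\id-\id\|_{L_2(\mu_\sigma)}\le\sigma\sqrt d$.

The density of $\mu_\sigma$ is smooth and log-concave, and the Hessian of its negative logarithm is at most $\sigma^{-2}$ times the identity. Multiplying it by $\ee^{-\kappa|x|^2}$ with a small $\kappa>0$ and normalizing, we obtain a regular measure $\mu\le(1+\delta)\mu_\sigma$. Convolution does not increase the $L_2$-norm, so \eqref{eq:L2} implies
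\begin{equation}\label{eq:small}
\mu(F)\le(1+\delta)\sqrt{|F|/|S|}\quad\mbox{for all Borel sets }F.
\end{equation}
Apply Lemma~\ref{le:diff} to $\mu$ and put $R:=P_tM$. Then $\id=R\,\id+tq_t+r$ with $r=r_t+P_t(\id-M\id)$. We take $\sigma$ and $\eta$ so small that
\begin{equation}\label{eq:G}
\mu(G)\ge1-\delta\quad\mbox{and}\quad\mu(|r|>t/4)\le\delta/2.
\end{equation}

Let $E_\lambda$ be the spectral projection of $-L$ onto $[0,\lambda]$ and define $T:=\one_GP_tE_\lambda M$. As a map into $L_2(\mu)$, the operator $M$ has norm at most $\sqrt2$, so $\|T\|\le2$. With $s=d/\lambda$ we have
$$\|T\|_\HS\le\|\one_GP_s\|_\HS\,\|\ee^{(t-s)L}E_\lambda\|\,\|M\|\le(C/s)^{d/4}\,\ee^{d}\sqrt2,$$
which is the asserted bound.

Now let $K$ and $\rho$ satisfy \eqref{eq:cond}. Since $S\subseteq5dB$, we have $|w|\le8dA$. Together with $\|P_t(1-E_\lambda)\|\le\ee^{-t\lambda}$ this gives $\|\one_GRw\|_{L_2(\mu)}\le t\delta$. By Chebyshev's inequality and \eqref{eq:G}, the points $x$ with $|Rw(x)|\le t/2$ and $|r(x)|\le t/4$ form a set of $\mu$-measure at least $1-2\delta$.

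Fix such an $x$ and write $Rw(x)=(5da,b)$ with $a\in\R$ and $b\in\R^d$. Then $R\rho(x)=1+a>0$. The point
$$y:=\frac{R(\rho\,\id)(x)}{R\rho(x)}=\frac{R\,\id(x)+b}{1+a}$$
is the barycenter of a probability measure on $K\cap S$. Hence $y\in K$ and $|y|\le5d$. Moreover,
$$x=y+tq_t(x)+(ay-b+r(x))\quad\mbox{and}\quad|ay-b+r(x)|\le\sqrt2\,\frac t2+\frac t4\le t.$$
Therefore $x\in K+tQ+tB\subseteq(1+2t)K$. Now \eqref{eq:small} yields
$$|S|\le\left(\frac{1+\delta}{1-2\delta}\right)^2(1+2t)^d\,|K|\le\ee^{7\delta+2td}\,|K|,$$
as claimed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Put $\delta:=\varepsilon/50\in[100^{-d},1/100]$. Note that fixed powers of $d$ and $1/\delta$ are bounded by $C^d$. Put further
$$\ell:=\log(24d^2/\delta^2)\quad\mbox{and}\quad\lambda:=d\ell/\delta.$$

\emph{Step 1: a rough approximation.} This step follows Nasz\'odi \cite{Na}. Let $c$ be the centroid of $K$ and let $x\in K$. The point $(x+c)/2$ is the centroid of $(x+K)/2\subseteq K$. By Gr\"unbaum's inequality, every halfspace containing it contains at least the fraction $\alpha=2^{-d}/\ee$ of $K$. By the epsilon-net theorem, a sample of size $Cd\alpha^{-1}\log(1/(\alpha\delta))\le C^d$ meets all these halfspaces with probability at least $1-\delta$. In this case its convex hull $Q_0$ contains $(K+c)/2$, and in particular $c$. Thus $K\subseteq2Q_0-Q_0$.

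In a fixed enumeration of the polytopes with rational vertices, let $Q$ be the first one with $Q\subseteq Q_0$ and $2Q_0-Q_0\subseteq3Q-2Q$. It exists because $2Q_0-Q_0$ lies in the interior of $3Q_0-2Q_0$. Using fresh points, it remains to achieve the error $49\delta$ on the class
$$\cK:=\{K\mbox{ convex body}\ :\ Q\subseteq K\subseteq\Omega\},\quad\mbox{where }\Omega:=3Q-2Q.$$
The problem is affinely invariant. So we may assume that $Q$ has centroid $0$ and $B\subseteq Q\subseteq dB$, see \cite[Theorem~4.1]{KLS}. We rescale Lebesgue measure such that $|\Omega|=1$. The Rogers--Shephard inequality $|Q-Q|\le4^d|Q|$ then gives $12^{-d}\le|K|\le1$ on $\cK$.

By Blaschke's selection theorem, $\cK$ has a finite $\delta/(N+1)$-net with respect to $\dist$. Passing from a body to its neighbor in the net changes the expected error of any $A_N$ by at most $\delta$. By the minimax theorem for a finite set of parameters, it suffices to prove that $e_N(\pi)\le44\delta$ for every finitely supported distribution $\pi$ on $\cK$, with one $N\le(C\lambda/d)^{d/2}$. The algorithms from Lemma~\ref{le:avg} return bodies from the support of $\pi$, so the output will be a convex body.

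\emph{Step 2: the conditional covariance is small.} We use a variant of the pinning argument, see \cite{Mo}. Let $\Gamma_n(x,y)$ be the conditional covariance of $f_K(x)$ and $f_K(y)$ given $X_1,\ldots,X_n$, regarded as an operator on $L_2(\Omega)$. Given these points, $X_{n+1}$ has the density $\bar f_n\le12^d$. By Bayes' formula,
$$\bar f_{n+1}(y)-\bar f_n(y)=\frac{\Gamma_n(X_{n+1},y)}{\bar f_n(X_{n+1})}.$$
Hence $\E_n\|\bar f_{n+1}-\bar f_n\|_{L_2}^2\ge12^{-d}\|\Gamma_n\|_\HS^2$. The increments of the martingale $(\bar f_n)$ are orthogonal, and $\|\bar f_N\|_{L_2}^2\le12^d$. So there is an $n<N$ with
\begin{equation}\label{eq:cov}
\E\|\Gamma_n\|_\HS\le12^dN^{-1/2}.
\end{equation}
We use only the first $n$ points and write $\bar f=\bar f_n$.

\emph{Step 3: the level sets of $\bar f$.} Put $u_0:=(12^{-d}\delta)^2$ and
$$v(u):=\frac{|\{x:\ |K|\,\bar f(x)\ge u\}|}{|K|}\quad\mbox{for }u>0.$$
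We claim that, for a suitable $N\le(C\lambda/d)^{d/2}$, with probability at least $1-\delta/(3d)$,
\begin{equation}\label{eq:level}
v(u)\le\ee^{13\delta}u^{-2\delta}\quad\mbox{for all }u\in[u_0,1].
\end{equation}

Condition on $X_1,\ldots,X_n$ and let $S_j:=\{\bar f\ge\ee^{-j}\}$. Consider the pairs of integers $(i,j)$ with
$$1\le i\le\log(1/u_0)+3,\qquad|j|\le15d,\qquad|S_j|\ge12^{-d}.$$
Since $\log(1/u_0)\le2\log(1/\delta)+5d\le15d$, there are at most $Cd^2$ such pairs, and $t_i:=i\delta/d\le1$. Let $T_{ij}$ be the operator from Lemma~\ref{le:key} for $S=S_j$ and $t=t_i$. It depends on the sample but not on $K$. Let $w_j$ be the function $w$ that belongs to $\rho=f_K/\bar f$ on $S_j$.

Each component of $w_j$ arises from $f_K-\bar f$ by a multiplication operator from $L_2(\Omega)$ to $L_2(S_j)$ of norm at most $5d\,\ee^j|S_j|^{-1/2}\le C^d$. If $\widetilde T$ is the composition of this operator with $T_{ij}$, then
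$$\E_n\|\widetilde T(f_K-\bar f)\|^2={\rm tr}(\widetilde T^*\widetilde T\,\Gamma_n)\le\|\widetilde T\|\,\|\widetilde T\|_\HS\,\|\Gamma_n\|_\HS\le C^d(\lambda/d)^{d/4}\|\Gamma_n\|_\HS.$$
We sum over the components and use Markov's inequality and a union bound. This shows that
\begin{equation}\label{eq:good}
\|T_{ij}w_j\|\le t_i\delta/2\quad\mbox{for all pairs }(i,j),
\end{equation}
except with conditional probability at most $C^d(\lambda/d)^{d/4}\|\Gamma_n\|_\HS$.

Suppose that \eqref{eq:good} holds and let $u\in[u_0,1]$. Put
$$j=\lceil\log(|K|/u)\rceil,\qquad A=\ee^j/|K|\in[1/u,\ee/u],\qquad i=\lceil\log A\rceil+1.$$
Then $v(u)\le|S_j|/|K|$, $|j|\le15d$ and $i\le\log(1/u)+3$. If $|S_j|<12^{-d}$, then $v(u)\le1$. Otherwise $(i,j)$ is one of our pairs. We have $\rho\le A$ on $S_j$ and $t_i\lambda=i\ell\ge\log A+\ell$, so
$$12\,dA\,\ee^{-t_i\lambda}\le\frac{\delta^2}{2d}\le\frac{t_i\delta}2.$$
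Thus \eqref{eq:cond} holds, and Lemma~\ref{le:key} gives $v(u)\le\ee^{7\delta+2i\delta}\le\ee^{13\delta}u^{-2\delta}$.

By \eqref{eq:cov}, the probability that \eqref{eq:level} fails is therefore at most $C^d(\lambda/d)^{d/4}N^{-1/2}$. This proves the claim.

\emph{Step 4: the entropy of $\bar f$.} The layer cake formula gives $\int_0^\infty v(u)\rd u=1$ and
$$\Ent(\bar f)-\log|K|=\int_0^\infty v(u)\Big(\log\frac1u-1\Big)\rd u\le\int_0^1v(u)\log\frac1u\rd u-1.$$
Since $v\le12^d$, the integral over $(0,u_0)$ is at most $12^d\cdot2\sqrt{u_0}=2\delta$. If \eqref{eq:level} holds, we obtain
$$\Ent(\bar f)-\log|K|\le2\delta+\frac{\ee^{13\delta}}{(1-2\delta)^2}-1\le21\delta.$$
In any case the left-hand side is at most $d\log12\le3d$, because $\Ent(\bar f)\le\log|\Omega|=0$. So its expectation is at most $22\delta$, and Lemma~\ref{le:avg} yields $e_N(\pi)\le e_n(\pi)\le44\delta$. Since $\lambda/d\le C\varepsilon^{-1}\log(d/\varepsilon)$, the theorem follows.
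\end{proof}

\section{A further application of Theorem~\ref{thm:gen}: monotone sets}\label{sec:appl}

Theorem~\ref{thm:gen} does not rely on convexity. Call a compact set $K\subseteq[0,1]^d$ of positive volume monotone if it contains the anchored box $[0,x]$ for each $x\in K$. Such sets occur as production sets in econometrics, see \cite{KST} for their estimation in fixed dimension. Let $e^{\rm mon}(N,d)$ be the $N$-th minimal error for this class.

\begin{thm}\label{thm:mon}
For all $d\ge2$ and $N\in\N$ we have
$$e^{\rm mon}(N,d)\ge\frac1{261}\,N^{-1/d}.$$
The curse of dimensionality holds for every $\varepsilon\in(0,1)$.
\end{thm}

\begin{proof}
Let $D=\{x\in[0,1]^d:x_1+\cdots+x_d\le1\}$, $t\in(0,1/3]$ and $D_0=(1-t)D$. Put
$$U=\{u\in[-1,1]^d:u_1+\cdots+u_d=1-t\}\quad\mbox{and}\quad H_u=\{x\in D:x_j>u_j\mbox{ for all }j\}.$$
Then $K_\Pi$ is monotone. Since $|H_u|\le t^d|D|$, we may take $\beta=(3t/2)^d$. For $x\in D$ the set $\{u\in U:x\in H_u\}$ is empty or a regular simplex. So a suitable multiple $\Lambda$ of the surface measure on $U$ gives
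$$h(x)=\frac14\left(\frac{x_1+\cdots+x_d-1+t}{t}\right)_+^{d-1}\le\frac14.$$
Using $1-t+tz\ge z$ for $z\in[0,1]$, we find
$$\frac{I(h)}{|D|}=\frac{td}4\int_0^1(1-t+tz)^{d-1}z^{d-1}\rd z\ge\frac{td}{4(2d-1)}\ge\frac t8.$$
Theorem~\ref{thm:gen} gives $a_N(\pi)\le1-t/(16\ee)$ if $N(3t/2)^d\le1/2$. The first assertion follows from Lemma~\ref{le:avg} with $t=\frac13N^{-1/d}$, since $96\ee<261$. Products of monotone sets are monotone. Hence the second assertion follows with $t=1/3$ by taking products, as in the proof of Theorem~\ref{thm1}.
\end{proof}

The proof of Theorem~\ref{thm2} uses barycenters and does not carry over to monotone sets. We do not know whether Theorem~\ref{thm:mon} is sharp up to a logarithmic factor, uniformly in $d$.

\end{document}
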